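\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\OO{{\mathcal O}}
\def\CB{{\mathcal B}}
\def\CC{{\mathcal C}}
\def\CE{{\mathcal E}}
\def\CF{{\mathcal F}}
\def\CK{{\mathcal K}}
\def\CL{{\mathcal L}}
\def\CN{{\mathcal N}}
\def\CT{{\mathcal T}}
\def\CU{{\mathcal U}}
\def\CV{{\mathcal V}}
\def\CZ{{\mathcal Z}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fh{{\mathfrak h}}
\def\fp{{\mathfrak p}}
\def\fs{{\mathfrak s}}
\def\rhobar{{\overline{\rho}}}
\newcommand{\cInd}{\operatorname{c-Ind}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Kos}{\operatorname{Kos}}
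\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gr}{\operatorname{gr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Flags and local Langlands in families]{Flags of Galois representations and the local Langlands correspondence in families for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field and let $\ell > n^2$ be a prime different from $p$. We identify the degenerate Whittaker spaces of the universal $\ell$-adic Emerton--Helm family for $\GL_n(F)$ with rings of functions on derived schemes of Galois-stable flags. It follows that this family is maximal Cohen--Macaulay, and that the same formula defines a unique local Langlands correspondence over every complete Noetherian local coefficient ring. We do not assume that $\ell$ is banal.
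\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\QQ_p$, and let $k$ be an algebraically closed field of characteristic $\ell \neq p$. The {\em local Langlands correspondence in families}, proposed by Emerton and Helm~\cite{EH}, attaches an admissible $A[\GL_n(F)]$-module $\pi(\rho)$ to a Galois representation $\rho: G_F \rightarrow \GL_n(A)$. Here $A$ is a complete Noetherian local $W(k)$-algebra, which is required to be reduced and $\ell$-torsion free. The main theorem of Helm's paper~\cite{H1} (Theorem 7.9) constructs $\pi(\rho)$ from a conjectural map out of the integral Bernstein center. Helm and Moss~\cite{H2,HM} later produced this map, so $\pi(\rho)$ always exists. The theory has since been developed for classical groups~\cite{DHKM,GK} and for degenerate representations~\cite{GH}.

This construction says little about the module it produces. One prescribes $\pi(\rho)$ at the generic points of $\Spec A$ and then takes a closure. Such a procedure gives no control on the depth of $\pi(\rho)$ or on its special fibers, and it has no meaning when $A$ is, say, Artinian. The categorical form of the correspondence predicts much more. Hellmann~\cite{Hel} conjectured, in characteristic zero, that the Iwahori invariants of the universal family are Cohen--Macaulay and come from the space of parameters equipped with a stable flag; the latter space also gives the coherent Springer sheaf of~\cite{BCHN}. Zhu (\cite{Zh}, section 4.5) made an integral conjecture of the same kind for the whole family.

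Our purpose is to prove this integral description when $\ell > n^2$, and to use it to remove the hypotheses on $A$. For a composition $\alpha$ of $n$ and a smooth representation $V$ of $\GL_n(F)$, let $V^{(\alpha)}$ be the Whittaker coinvariants of the corresponding Jacquet module of $V$. Let $\Fl_{\alpha}(\rho)$ be the derived scheme of flags of type $\alpha$ that are stable under $\rho$. Our main result, Theorem~\ref{thm:main}, states that for {\em any} complete Noetherian local $A$ with residue field $k$, there is a unique co-Whittaker module $\Pi(\rho)$ such that
$$\Pi(\rho)^{(\alpha)} \cong H^0(\Fl_{\alpha}(\rho),\OO) \quad \text{for all } \alpha,$$
compatibly with the Bernstein centers of the Levi subgroups. Its formation commutes with base change. For a universal framed deformation it is the family of Emerton and Helm, and that family is maximal Cohen--Macaulay.

No condition relates $\ell$ to the order $q$ of the residue field of $F$. In particular the theorem applies when $q \equiv 1$ modulo $\ell$, and when there are cuspidal representations that are not supercuspidal. The hypothesis we actually need is that $\ell$ exceed the dimension of $\End(\rhobar^{\mathrm{ss}})$. One would like the theorem for every $\ell \neq p$. We have not proved this; Remark~\ref{rem:small} locates the two obstacles.

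The difficulty is to show that the functions on $\Fl_{\alpha}(\rho)$ are generated by invariants of the graded pieces of the flag. In section~\ref{sec:flags} we degenerate this to a statement about cyclic quivers, which is proved in section~\ref{sec:quivers}. The essential point there is that a certain representation of a product of general linear groups is trivial. We spread this representation out to a vector bundle of degree zero on a product of Grassmannians inside a space of lattices, and we show that the bundle is nonnegative on lines. The positivity is established in section~\ref{sec:lattices}. It comes from a duality that lets us trade logarithmic forms for logarithmic vector fields, together with a vanishing theorem of Akizuki--Nakano type (section~\ref{sec:vanishing}).

Several ideas are borrowed. The vanishing theorem is a logarithmic variant of a theorem of Petrov~\cite{P}, and builds on the method of~\cite{DI}. Lusztig~\cite{L} related cyclic quivers to chains of lattices. Koszul complexes like ours were studied by Ginzburg~\cite{Gi} for commuting matrices, and by Bezrukavnikov--Riche~\cite{BR} on Bott--Samelson varieties of finite type. Our use of positivity along lines is related to the global generation theorem of Davis--Vilonen~\cite{DV}, and the filtration in the proof of Theorem~\ref{thm:good} is modeled on the Wakimoto filtration of~\cite{AB}.

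\section{The integral Bernstein center} \label{sec:center}

We begin with notation and with the results we need from~\cite{H1,H2,HM}. Write $G_m = \GL_m(F)$. Let $Z_m$ be the center of the category of smooth $W(k)[G_m]$-modules, and let $W_m = \cInd_U^{G_m} \Psi$, where $\Psi$ is a generic character of the upper unipotent subgroup $U$. By a {\em coefficient ring} we mean a complete Noetherian local $W(k)$-algebra with residue field $k$. Galois representations are continuous. We write $\nu$ both for $|\det|$ and for the cyclotomic character. We use the Tate normalization of local Langlands: the parameter of a representation $\pi$ of $G_m$ is the unitarily normalized parameter of $\pi \otimes \nu^{(1-m)/2}$.

Let $\alpha = (\alpha_1,\dots,\alpha_s)$ be a composition of $n$, and let $Z_{\alpha}$ be the Bernstein center of $\prod_j G_{\alpha_j}$. For a smooth $W(k)[G_n]$-module $V$, form the unnormalized Jacquet module for the upper triangular parabolic of type $\alpha$, and twist its $j$th factor by $\nu^{-(\alpha_{j+1} + \dots + \alpha_s)}$. (With this twist, parameters add.) The coinvariants of the result under a generic character form a $Z_{\alpha}$-module $V^{(\alpha)}$.

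The functors $V \mapsto V^{(\alpha)}$ are exact and commute with change of coefficients. Up to twist they are iterated Bernstein--Zelevinsky derivatives. Hence a module $V$ with $V^{(\alpha)} = 0$ for all $\alpha$ is zero (\cite{EH}, section 3.1). An admissible $A[G_n]$-module $V$ is {\em co-Whittaker} if $V^{(n)}$ is free of rank one over $A$ and every nonzero quotient $V'$ of $V$ has $(V')^{(n)} \neq 0$.

On the Galois side, let $I'$ be the kernel of the map from the inertia group onto $\ZZ_{\ell}$. Then $G_F \cong I' \rtimes (\ZZ_{\ell} \rtimes \hat{\ZZ})$, and the second factor contains the dense subgroup
$$\Gamma_q = \langle \phi,\sigma \mid \phi\sigma\phi^{-1} = \sigma^q \rangle.$$
Any $\rho: G_F \rightarrow \GL_n(A)$ over a coefficient ring decomposes functorially as
\begin{equation} \label{eq:tame}
\rho = \bigoplus_{\tau} \Ind_{G_{\tau}}^{G_F} (\tilde\tau \otimes \rho_{\tau}).
\end{equation}
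Here $\tau$ runs over the irreducible representations of $I'$ up to conjugacy, $G_{\tau}$ is the stabilizer of $\tau$, $\tilde\tau$ is a fixed extension of $\tau$ to $G_{\tau}$ over $W(k)$, and $\rho_{\tau}$ is trivial on $I'$ (\cite{CHT}, section 2.4.4). The group $\Gamma_q \cap G_{\tau}$ is isomorphic to $\Gamma_{q_{\tau}}$ for a power $q_{\tau}$ of $q$.

Let $X_{q,m}$ be the open and closed subscheme of $\Hom(\Gamma_q,\GL_m)_{W(k)}$ on which the eigenvalues of $\sigma$ are $\ell$-power roots of unity. It is reduced and flat over $W(k)$, and is a complete intersection of codimension $m^2$ in $\GL_m^2$~\cite{H2}. By (\ref{eq:tame}), the universal framed deformation ring $R_{\rhobar}^{\Box}$ is formally smooth over a completed local ring of a product of such schemes. It too is a reduced, flat complete intersection. We write $\rho^{\Box}$ for the universal framed deformation.

\begin{theorem} \label{thm:known}
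\begin{enumerate}
\item {\rm (\cite{H1})} For each primitive idempotent $e$ of $Z_m$, the module $(eW_m)^{(m)}$ is free of rank one over $eZ_m$. If $V$ is a co-Whittaker $A[G_n]$-module, then $Z_n$ acts on $V$ through a map $Z_n \rightarrow A$, and $V$ is a quotient of $W_n \otimes_{Z_n} A$.
\item {\rm (\cite{H2,HM})} Local Langlands and (\ref{eq:tame}) identify $Z_m$ with the product of the rings $\bigotimes_{\tau} \OO(X_{q_{\tau},m_{\tau}})^{\GL_{m_{\tau}}}$, over all possible ranks $(m_{\tau})$ of the $\rho_{\tau}$.
\item {\rm (\cite{EH,H1,HM})} Let $A$ be a reduced, $\ell$-torsion free coefficient ring and let $\rho: G_F \rightarrow \GL_n(A)$. There is a unique $A$-torsion free co-Whittaker module $\pi(\rho)$ whose fiber at each minimal prime $\fa$ is dual to the representation attached to $\rho_{\fa}^{\vee}$ by the Breuil--Schneider correspondence.
\end{enumerate}
\end{theorem}

\begin{lemma} \label{lemma:cyclic}
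If $V$ is a quotient of $W_n \otimes_{Z_n} A$ and $e$ is a primitive idempotent of $Z_{\alpha}$, then $eV^{(\alpha)}$ is a cyclic $eZ_{\alpha} \otimes A$-module.
\end{lemma}
\begin{proof}
The Jacquet module of $W_n$ is $W_{\alpha_1} \otimes \dots \otimes W_{\alpha_s}$. This is~\cite{BH}, Theorem 2.2, and it holds over $W(k)$ for the same reason: only the open cell contributes to the Bruhat filtration. Now apply Theorem~\ref{thm:known}(1).
\end{proof}

\section{A vanishing theorem} \label{sec:vanishing}

In this section and the next two, all schemes are over $k$.

\begin{proposition} \label{prop:vanishing}
Let $Z$ be a smooth projective variety and $\partial = \sum H$ a simple normal crossings divisor. Suppose that $Z$ is Frobenius split compatibly with each $H$. Let $g$ be a morphism from $Z$ to a quasi-projective scheme, and let $\sum n_H H$ be a $g$-ample divisor with every $n_H$ nonzero. Let $E$ be the sum of those $H$ with $n_H < 0$. Then
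$$R^b g_* \bigl(\Omega^a_Z(\log \partial)(-E)\bigr) = 0 \quad \text{for } a + b > \dim Z.$$
\end{proposition}
\begin{proof}
Choose $N$ prime to $\ell$ and larger than every $|n_H|$. Let $\CZ \rightarrow Z$ be the $N$th root stack along the divisors $H$. It is a smooth, proper, tame Deligne--Mumford stack, on which $H$ pulls back to $N\tilde H$. For a sufficiently ample $L$ on the target of $g$, put $\CL = \OO(\sum n_H \tilde H) \otimes g^*L$. Then $\CL^N$ is the pullback of an ample bundle on $Z$. Taking invariants in local coordinates shows that $\Omega^a_{\CZ} \otimes \CL$ has direct image $\Omega^a_Z(\log \partial)(-E) \otimes g^*L$. It is thus enough to prove that
\begin{equation} \label{eq:KAN}
H^b(\CZ,\Omega^a_{\CZ} \otimes \CL) = 0 \quad \text{for } a + b > \dim Z.
\end{equation}

The compatible splitting is a section of $\omega_Z(\partial)^{1-\ell}$. It pulls back to a section of $\omega_{\CZ}(\sum \tilde H)^{1-\ell} \subseteq \omega_{\CZ}^{1-\ell}$, which is a splitting generically and therefore everywhere. So $\CZ$ is Frobenius split.

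Let $\Fr$ be the absolute Frobenius, and let $\CK = \Fr_*\Omega^{\bullet}_{\CZ}$, whose $a$th cohomology sheaf is $\Omega^a_{\CZ}$. We claim that $\Fr^*\CK$ is the sum of its shifted cohomology sheaves. Indeed $\CK = R{\mathcal H}om_{\Fr_*{\mathcal D}}(\Fr_*\OO,\Fr_*\OO)$, where ${\mathcal D}$ is the sheaf of crystalline differential operators. By~\cite{BMR}, section 2.2, the algebra $\Fr^*\Fr_*{\mathcal D}$ is canonically the endomorphism algebra of a locally free module of rank $\ell^{\dim Z}$ over ${\mathcal S} = \Sym \Fr^*T_{\CZ}$. Under the resulting Morita equivalence, $\Fr^*\Fr_*\OO$ corresponds to a line bundle on the zero section. Hence $\Fr^*\CK \cong R{\mathcal H}om_{\mathcal S}(\OO,\OO)$, and the Koszul resolution proves the claim.

The spectral sequence $H^b(\Omega^a \otimes \CL) \Rightarrow H^{a+b}(\CK \otimes \CL)$ maps to the one for $\Fr^*(\CK \otimes \CL)$. The map is injective on the initial page because $\CZ$ is split, and the target degenerates. So the source degenerates. The terms of $\CK \otimes \CL$ are $\Fr_*(\Omega^a \otimes \CL^{\ell})$, so (\ref{eq:KAN}) for $\CL^{\ell}$ implies (\ref{eq:KAN}) for $\CL$. Serre vanishing finishes the proof.
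\end{proof}

\section{Chains of lattices} \label{sec:lattices}

Fix $r \geq 2$ and $m \geq 1$. Grade $k[x]$ by $\ZZ/r$, with $x$ in degree one, and put $t = x^r$. Modules are graded, and homomorphisms have degree zero. Let $\Lambda^0$ be the free module with one generator $e_i$ in each degree $i$.

Let $Q$ be the Quot scheme of submodules $\Lambda \subseteq \Lambda^0$ such that $M = \Lambda^0/\Lambda$ has dimension $m$ in each degree. The characteristic polynomial $\Delta(t)$ of $t$ on $M_i$ is independent of $i$, and $Q$ is projective over the space of such polynomials. On $Q$ we have the line bundles
$$\theta_i(\Lambda) = \Lambda_i/x\Lambda_{i-1}, \qquad \OO(1) = \bigotimes_i \det M_i,$$
and $\OO(1)$ is globally generated. At each closed point $\Lambda$ is isomorphic to $\Lambda^0$.

Fix $i_0 \in \ZZ/r$, and let $\varpi$ be the projective morphism from $Q$ to a product of Quot schemes that remembers the $k[t]$-modules $\Lambda_i$ for $i \neq i_0$. Each fiber of $\varpi$ is closed in $\PP(\Lambda_{i_0+1}/x^2\Lambda_{i_0-1}) = \PP^1$. We call the one-dimensional fibers {\em lines}. On a line, $\OO(1)$ and $\theta_{i_0+1}$ have degree $1$, $\theta_{i_0}$ has degree $-1$, and the other $\theta_i$ have degree $0$.

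Let $X$ be the scheme of chains $\Lambda^0 \supset \Lambda^1 \supset \dots \supset \Lambda^m$ in which each $L^j = \Lambda^{j-1}/\Lambda^j$ has dimension one in every degree. Let $f: X \rightarrow Q$ send a chain to $\Lambda^m$. Then $t$ acts on $L^j$ by a function $z_j$, and $(z_j): X \rightarrow {\mathbb A}^m$ is projective. Let $H_{j,i}$ be the zero locus of $x: L^j_{i-1} \rightarrow L^j_i$, so that $\operatorname{div}(z_j) = \sum_i H_{j,i}$.

The modules of dimension one in every degree form a stack $\CT = [{\mathbb A}^r/{\mathbb G}_m^r]$. To choose $\Lambda^j$ is to choose $L^j$ in $\CT$ and a surjection in the rank $r$ vector bundle $\Hom(\Lambda^{j-1},L^j)$. Thus $X$ is smooth of dimension $mr$, and $D = \sum H_{j,i}$ has simple normal crossings. Its $mr$ components meet in the single point $\Lambda^j = x^j\Lambda^0$.

Given subsets $I_1,\dots,I_m$ of $\ZZ/r$, we call the smooth variety $Z = \bigcap_j \bigcap_{i \in I_j} H_{j,i}$ a {\em stratum}. The remaining $H_{j,i}$ cut out its boundary $\partial$. We say that $Z$ is {\em special} if no $I_j$ is empty. Special strata are projective.

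\begin{definition}
A bounded coherent complex $\CF$ on $X$ is {\em good} if $Rf_*\CF$ and $R(\varpi f)_*(\CF \otimes f^*\OO(-1))$ have no cohomology in positive degrees.
\end{definition}

The fibers of $\varpi$ have dimension at most one. So, given the first condition, the second says that
\begin{equation} \label{eq:nef}
R^1\varpi_*\bigl((R^0f_*\CF)(-1)\bigr) = 0.
\end{equation}
Good complexes are stable under extensions and under $\CF \mapsto \CF[1]$. As $R^1\varpi_*$ is right exact, they are also stable under tensoring with the pullback of a globally generated vector bundle on $Q$.

There is also a form of Nakayama's lemma. Suppose that $\CF$ is equivariant for the action of ${\mathbb G}_m$ that rescales $x$, and that the cone of $z_j$ on $\CF$ is good. Then $\CF$ is good. For otherwise consider the top cohomology sheaf of the offending direct image, as a module over $k[z_1,\dots,z_m]$. Its support in ${\mathbb A}^m$ is nonempty, closed and ${\mathbb G}_m$-stable, yet avoids $z_j = 0$, which is impossible.

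The goal of this section is:

\begin{theorem} \label{thm:good}
For every stratum $Z$ and every $a$, the complex $\Omega^a_Z[a]$ is good.
\end{theorem}

We first compare forms with vector fields. Let $T \subset T_X(-\log D)$ be the subbundle of logarithmic vector fields that kill every $z_j$.

\begin{lemma} \label{lemma:duality}
We have $\det T \cong f^*\OO(1)$. Moreover, there are a vector bundle $\CV$ on $X$, a globally generated vector bundle $\CB$ on $Q$, and exact sequences
$$0 \rightarrow T \rightarrow \CV \rightarrow \OO^N \rightarrow 0, \qquad 0 \rightarrow T^{\vee} \rightarrow \CV \rightarrow f^*\CB \rightarrow 0.$$
\end{lemma}
\begin{proof}
The Lie algebra of ${\mathbb G}_m^r$ generates the logarithmic vector fields on ${\mathbb A}^r$ that kill the product of the coordinates, and the scalars are the only relation. Hence the tower defining $X$ filters $T$ with quotients
$$T_j = \Hom(\Lambda^{j-1},L^j)/\OO,$$
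where $\OO$ is spanned by the projection. Put $M' = \Lambda^0/\Lambda^{j-1}$. Then $R\Hom(M',L^j)$ is the complex $\bigoplus_i \Hom(M'_i,L^j_i) \rightarrow \bigoplus_i \Hom(M'_i,L^j_{i+1})$, whose determinant is trivial. So $\det T_j \cong \det \Hom(\Lambda^0,L^j) = \bigotimes_i L^j_i$, which gives the first claim.

Set $\fb_j = \End(\Lambda^j)$ and $\fs_j = \OO \cdot 1 \oplus \Hom(\Lambda^{j-1},\Lambda^j)$. These are $\OO_X$-modules of infinite rank, and $\fs_j$ lies in both $\fb_{j-1}$ and $\fb_j$. The quotients
$$\fb_{j-1}/\fs_j = T_j, \qquad \fb_j/\fs_j = \Ext^1(L^j,\Lambda^j)/\OO$$
are vector bundles of rank $r-1$. Let $\CU$ be the quotient of $\bigoplus_{j=0}^m \fb_j$ that identifies the two copies of each $\fs_j$. Each $\fb_j$ embeds in $\CU$.

A section $\xi$ of $\fb_j$ defines a vector field, which fixes $\Lambda^0,\dots,\Lambda^j$ and applies $1 + \epsilon\xi$ to the later modules. This field deforms all the successive quotients trivially, so it lies in $T$. We obtain a filtered map $\CU/\fb_m \rightarrow T$. It is an isomorphism on each graded piece $\fb_{j-1}/\fs_j$, and hence an isomorphism.

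We next show that $\CU/\fb_0 \cong T^{\vee}$. Sections $\xi$ of $\fb_j$ and $\eta$ of $\fb_{j'}$ both act on $\Lambda^0[\Delta^{-1}]$. Take the trace of $\xi\eta$ on the degree zero part, expand it in powers of $t^{-1}$, and let $\kappa(\xi,\eta)$ be the constant term. Let $\xi_i$ and $\eta_i$ be the scalars by which $\xi$ and $\eta$ act on $\theta_i(\Lambda^j)$ and $\theta_i(\Lambda^{j'})$ respectively. Define
$$\beta(\xi,\eta) = \begin{cases} \kappa(\xi,\eta) - \sum_i \xi_i\eta_i & \text{if } j \leq j', \\ 0 & \text{if } j \geq j'. \end{cases}$$
The formulas agree for $j = j'$, since $\kappa(\xi,\eta)$ is then the trace on $\Lambda^j_0/t\Lambda^j_0$. A section of $\fs_j$ acts by the same scalar on $\theta_i(\Lambda^j)$ and $\theta_i(\Lambda^{j-1})$, because the map between these is generically an isomorphism. So $\beta$ descends to a pairing between $\CU/\fb_m$ and $\CU/\fb_0$. It is triangular, so to see that it is perfect we need only consider the induced pairings between $\fb_{j-1}/\fs_j$ and $\fb_j/\fs_j$.

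This can be checked at closed points, so we may take $j = m = 1$. The locus of $\Lambda^1$ at which the pairing degenerates is closed. It is stable under rescaling $x$ and under automorphisms of $\Lambda^0$. Suppose it is nonempty; then it meets the projective fiber $z_1 = 0$. The diagonal torus and the elementary automorphisms $e_i \mapsto e_i + cxe_{i-1}$ generate a connected solvable group of automorphisms of $\Lambda^0/t\Lambda^0$. By Borel's theorem the locus contains a fixed point of this group.

Such a point has the form $\Lambda^1 = \bigoplus_i x^{n_i}k[x]e_i$ with $n_i \leq n_{i+1} + 1$. If $n_i \geq 2$ then $n_{i+1} = 0$, as $L^1_{i+1}$ has dimension one, and this is a contradiction. Since $\sum n_i = r$, we get $\Lambda^1 = x\Lambda^0$. At this point both $\fb_0/\fs_1$ and $\fb_1/\fs_1$ are $k^r$ modulo the scalars, and
$$\beta(\xi,\eta) = \sum_i \xi_i(\eta_{i+1} - \eta_i).$$
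This pairing is perfect in every characteristic. So the locus is empty.

Finally, $\Delta\fb_0$ lies in every $\fs_j$. Put $\CV = (\CU/\Delta\fb_0)^{\vee}$ and $\CB = (\fb_m/\Delta\fb_0)^{\vee}$. The bundle $\CB$ is defined on $Q$, where it is a quotient of the free module $(\Delta^{-1}\fb_0/\Delta\fb_0)^{\vee}$. As $\fb_0/\Delta\fb_0$ is free, the isomorphisms $\CU/\fb_0 \cong T^{\vee}$ and $\CU/\fb_m \cong T$ give the two sequences.
\end{proof}

We now attach signs to the boundary components of a special stratum $Z$. Fix distinct integers $h^m_i$, for $i \in \ZZ/r$, such that $h^m_{i_0+1} > h^m_{i_0}$. We call them {\em heights}. Writing line bundles additively, $\sum_i h^m_i\theta_i$ is $\varpi$-ample.

For each $j$ we have
$$H_{j,i} = L^j_i - L^j_{i-1} = \theta_i(\Lambda^{j-1}) - \theta_i(\Lambda^j),$$
and on $H_{j,i}$ we have $\theta_i(\Lambda^{j-1}) = L^j_i$. For $c \in \ZZ/r$, let $c^+$ and $c^-$ be the next and the previous elements of $I_j$ in the cyclic order. The following relations then hold in $\operatorname{Pic}(Z)$:
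\begin{align*}
\theta_c(\Lambda^j) &= \theta_c(\Lambda^{j-1}) - H_{j,c} && (c \notin I_j),\\
\theta_i(\Lambda^j) = L^j_{i-1} &= \theta_{i^-}(\Lambda^{j-1}) + \textstyle\sum_{c \notin I_j,\ c^+ = i} H_{j,c} && (i \in I_j).
\end{align*}
Define heights $h^{j-1}$ by permuting $h^j$: put $h^{j-1}_c = h^j_c$ for $c \notin I_j$, and $h^{j-1}_{i^-} = h^j_i$ for $i \in I_j$. Note that $h^j$ depends only on $I_{j+1},\dots,I_m$. Since the $\theta_i(\Lambda^0)$ are trivial, we obtain
\begin{equation} \label{eq:heights}
\sum_i h^m_i\theta_i(\Lambda^m) = \sum_j \sum_{c \notin I_j} (h^j_{c^+} - h^j_c)H_{j,c}.
\end{equation}
No coefficient on the right is zero. Let $E_Z$ be the sum of the components whose coefficient is negative.

\begin{lemma} \label{lemma:special}
If $Z$ is special, then $\Omega^a_Z(\log \partial)(-E_Z)[a]$ is good for every $a$.
\end{lemma}
\begin{proof}
As no $I_j$ is empty, $T|_Z$ maps onto $T_Z(-\log \partial)$ with free kernel. Thus $\omega_Z(\partial)^{-1} \cong f^*\OO(1)$. This bundle has a section that is nonzero at the point where the $\dim Z$ components of $\partial$ meet. By the criterion of Mehta and Ramanathan (\cite{BK}, Proposition 1.3.11), $Z$ is split compatibly with these components.

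The relations above show that each $L^j_i$ is represented on $Z$ by a divisor supported on $\partial$. So some ample divisor is supported on $\partial$. Adding a large multiple of (\ref{eq:heights}) to it gives a divisor that is ample relative to $\varpi f$, hence also relative to $f$, and whose coefficients have the signs in (\ref{eq:heights}). Now
$$\textstyle\bigwedge^a T_Z(-\log \partial) \cong \Omega_Z^{\dim Z - a}(\log \partial) \otimes f^*\OO(1).$$
So Proposition~\ref{prop:vanishing}, applied to $f$ and to $\varpi f$, shows that $\bigwedge^a T_Z(-\log \partial)(-E_Z)[a]$ is good for all $a$. By the first sequence of Lemma~\ref{lemma:duality}, so is $(\bigwedge^a \CV|_Z)(-E_Z)[a]$.

By the second sequence, $\Omega^1_Z(\log \partial)$ is a subbundle of $\CV|_Z$, and the quotient is an extension of $f^*\CB$ by a free module. The cokernel of $\Omega^a_Z(\log \partial) \rightarrow \bigwedge^a \CV|_Z$ is therefore filtered by sheaves $\Omega^{a'}_Z(\log \partial) \otimes f^*\bigwedge^{a''}\CB$ with $a' < a$. By induction on $a$, this cokernel becomes good after twisting by $-E_Z$ and shifting by $a-1$. The lemma follows.
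\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
Consider complexes $\Omega^a_Z(\log D')(-E')[a]$, where $Z$ is a stratum and $0 \leq E' \leq D' \leq \partial$. For a boundary component $H$ not in $D'$ we have exact sequences
\begin{gather*}
0 \rightarrow \Omega^a_Z(\log D') \rightarrow \Omega^a_Z(\log(D'+H)) \rightarrow \Omega^{a-1}_H(\log D') \rightarrow 0, \tag{$+$}\\
0 \rightarrow \Omega^a_Z(\log(D'+H))(-H) \rightarrow \Omega^a_Z(\log D') \rightarrow \Omega^a_H(\log D') \rightarrow 0. \tag{$-$}
\end{gather*}
Either one reduces the goodness of our complex to two other cases. In the first case $Z$ is replaced by $H$. In the second, $H$ is added to $D'$, and also to $E'$ if we used $(-)$.

Starting from $D' = 0$, we treat the divisors $H_{j,c}$ for $j = m, m-1, \dots, 1$ in turn, so as to arrive only at the complexes of Lemma~\ref{lemma:special}. When we reach $j$, the final sets $I_{j+1},\dots,I_m$ are known, and so are the heights $h = h^j$.

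Suppose that $I_j$ is nonempty. Run through the $c \notin I_j$ in decreasing cyclic order, starting just below an element of $I_j$. When we reach $c$, its successor $c^+$ in the final set $I_j$ is already known. We apply $(+)$ to $H_{j,c}$ if $h_{c^+} > h_c$, and $(-)$ otherwise. This produces the signs of (\ref{eq:heights}).

Suppose that $I_j$ is empty. Apply $(+)$ to the $H_{j,i}$ in order of increasing height. Each time, we split off a complex on $H_{j,i}$, for which $D'$ contains the $H_{j,c}$ with $h_c < h_i$ and $E'$ does not. We treat the other $c$ as in the previous paragraph. Every element of the final $I_j$ then has height at least $h_i$, so all signs are again correct.

One complex remains: $I_j$ is still empty, and every $H_{j,i}$ lies in $D'$ but not in $E'$. By Nakayama's lemma we may tensor it with $\OO/z_j$. This sheaf is filtered with quotients
$$\OO_{H_{j,i}}\Bigl(-\sum_{h_c > h_i} H_{j,c}\Bigr),$$
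and the twist is the one required for $I_j = \{i\}$. For $H = H_{j,i}$, the restriction of $\Omega^a_Z(\log D')$ to $H$ is an extension of $\Omega^{a-1}_H(\log(D'-H))$ by $\Omega^a_H(\log(D'-H))$. So this case too reduces to complexes of the required form, and their shifts by $[1]$.
\end{proof}

\section{Cyclic quivers} \label{sec:quivers}

Let $e \geq 1$, and let $V = \bigoplus_{i \in \ZZ/e} V_i$ be a nonzero graded vector space with $\dim V_i = d_i$. Put $H = \prod_i \GL(V_i)$, with Lie algebra $\fh$, and let $E$ be the space of endomorphisms of $V$ of degree one. Let $Y = H/P$ be the variety of graded partial flags in $V$ of some fixed type. The elements that preserve the flag form subbundles $E_P \subseteq E$ and $\fh_P \subseteq \fh$ on $Y$. Let $\tilde E$ be the total space of $E_P$; it is projective over $E$.

\begin{proposition} \label{prop:hodge}
Suppose that $\ell > d_i$ for all $i$. Then $H^b(\tilde E,\Omega^a) = 0$ for $b > a$, and the only weight of $H$ on $N^a = H^a(\tilde E,\Omega^a) \otimes_{k[E]} k$ is zero.
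\end{proposition}
\begin{proof}
Choose $w > \max d_i$. Let $K^0$ be the free $\ZZ/e$-graded module over a polynomial ring $k[u]$ with $w$ generators in each degree. Let $S$ be the variety of submodules $K \subseteq K^0$ with $K^0/K$ of dimension $(d_i)$, equipped with a complete flag in each $(K/uK)_i$. The map $S \rightarrow [E/H]$ given by $K^0/K$ is smooth and surjective. Let $\mu: \tilde S \rightarrow S$ be the pullback of $\tilde E$. Thus $\tilde S$ is smooth and irreducible, and also records a chain $K^0 \supseteq K^1 \supseteq \dots \supseteq K$.

A smooth map is \'etale locally the projection from a product with an affine space. By the K\"unneth formula, the first assertion is therefore equivalent to the vanishing of $R^b\mu_*\Omega^a_{\tilde S}$ for $b > a$. Granting this, pullback of forms identifies $R^a\mu_*\Omega^a_{\tilde S}$ with the sheaf on $S$ attached to the equivariant $k[E]$-module $H^a(\tilde E,\Omega^a)$. (Compare both on the $H$-torsor over $S$.)

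Put $t = u^e$ and $r = ew$. We view $K$ as an increasing chain of $k[t]$-lattices $K_i$ in $k(t)^r$, with $K_{i-e} = tK_i$. The flags refine it to a {\em complete} chain, that is, one with one-dimensional steps. Fix a complete chain $\Lambda^0$ refining $K^0$. The points of $Q$ are complete chains, indexed so that $\Lambda_i$ has colength $m$ in $\Lambda^0_i$. For large $m$ we thus get a map $\iota: S \rightarrow Q$. It is a closed immersion, because it is proper and each $K_i$ is the member of $\Lambda$ with a prescribed index.

We claim that for some such $m$ there are a stratum $Z$ and a morphism $g: Z \rightarrow \tilde S$ over $Q$ whose generic fiber has a point of degree prime to $\ell$. Let $\FF$ be the splitting field, over the function field of $\tilde S$, of the characteristic polynomial of $t$ on $(K^0/K)_0$. Its degree divides $d_0!$. Over $\FF$, refine the generic chain $K^{\bullet}$ to a composition series. Each factor is either one-dimensional, or has dimension one in each degree with $t$ acting invertibly.

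We follow this series with a sequence of complete chains over $\FF$, starting at $\Lambda^0$. We use three kinds of step from section~\ref{sec:lattices}:
\begin{enumerate}
\item[(a)] $I_j = \ZZ/r$, which only reindexes the chain;
\item[(b)] $I_j$ the complement of a point, which reindexes the chain and changes one member in each period arbitrarily;
\item[(c)] $I_j$ empty, which replaces each member by a sublattice of colength one.
\end{enumerate}
Suppose that the current chain refines $K'$, and that $K''$ is the next term of the series. If $K'/K''$ is one-dimensional with $u = 0$, then steps (b) that leave the members of $K'$ alone lead to a chain refining both $K'$ and $K''$. Otherwise $K'/K''$ is supported at a nonzero value of $t$, where all members of the chain agree. One step (c) then leads to a chain refining $K''$. At the end we use steps (b), leaving $K$ alone, to reach the given refinement of $K$, and steps (a) to make $m$ large.

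We have produced an $\FF$-point of the stratum $Z$ defined by these sets $I_j$. On all of $Z$, the members with the relevant indices satisfy the same inclusions as they do at this point, by the description of (a), (b) and (c). They define the morphism $g$, and the claim follows.

The closure of our point has a cycle class $\gamma \in H^c(Z,\Omega^c)$, where $c = \dim Z - \dim \tilde S$. The class $g_*\gamma$ is its degree, which is a unit. By the projection formula, $g_*(\gamma \cup -)$ is a left inverse of $g^*$ up to this unit; see~\cite{CR} for these operations on Hodge cohomology in characteristic $\ell$. Hence $\iota_*R^b\mu_*\Omega^a_{\tilde S}$ is a direct summand of $R^bf_*\Omega^a_Z$. Theorem~\ref{thm:good} now gives the first assertion. By (\ref{eq:nef}) it also shows, for every choice of $i_0$, that the restriction of $R^a\mu_*\Omega^a_{\tilde S}$ to a line in $S$ has no quotient line bundle of negative degree.

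The modules $K$ containing $uK^0$ form a product of Grassmannians, lying over $0 \in E$. Given $i$ with $d_i > 0$, let $K_i$ vary in the pencil between two lattices $K' \subset K''$, where $K^0_{i-1} \subseteq K' \subset K'' \subseteq K^0_i$ and $\dim K''/K' = 2$. Keep the other degrees fixed. Refining by a fixed chain through $K'$ and $K''$ gives a line in $S$. On it $(K^0/K)_i \cong \OO(1) \oplus \OO^{d_i-1}$, and the other graded pieces are trivial. So $R^a\mu_*\Omega^a_{\tilde S}$ restricts to $\bigoplus_{\lambda} \OO(\lambda_{i,1})$. Here $\lambda$ runs over the weights of $N^a$, and $\lambda_{i,1}$ is the first coordinate for $\GL(V_i)$.

Thus $\lambda_{i,1} \geq 0$. By Weyl symmetry, every coordinate of every weight is nonnegative. The scalars act trivially on $\tilde E$, so the coordinates of $\lambda$ sum to zero. Hence $\lambda = 0$.
\end{proof}

Let $\Kos$ be the Koszul complex, on the total space of $E_P \oplus \fh_P$, of the section $(x,y) \mapsto [y,x]$ of $E_P$. We regard it as a complex of sheaves on $Y$, and put
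$$\CC = R\Gamma(Y,\Kos), \qquad B = k[E \oplus \fh].$$
These are graded, with the coordinates in internal degree one and the Koszul generators in internal degree two. (In fact they are bigraded, by the degrees in $x$ and in $y$.) The cohomology of $\CC$ is finite over $B$. Each word in $x$ and $y$ whose $x$-degree is divisible by $e$ has a trace on each graded piece $\gr_j V_i$ of the flag, and this trace defines an element of $H^0(\CC)$.

\begin{theorem} \label{thm:koszul}
Suppose that $\ell > \sum_i d_i^2$. Then $H^b(\CC) = 0$ for $b > 0$, and $H^0(\CC)$ is generated as a $B$-algebra by these traces.
\end{theorem}
\begin{proof}
On $\tilde E$, the inclusion of the complex $[\fh_P \rightarrow E_P]$ in $[\fh \rightarrow T_{\tilde E}]$ has quotient $[T_Y = T_Y]$. So $\Kos$ is quasi-isomorphic to the Koszul complex on $\tilde E \times \fh$ of the vector field given by the action. It follows that
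$$\CC \otimes^L_{k[\fh]} k \cong \bigoplus_a R\Gamma(\tilde E,\Omega^a)[a].$$
By Proposition~\ref{prop:hodge} and the graded Nakayama lemma, $H^b(\CC) = 0$ for $b > 0$. Moreover, the space of generators $N = H^0(\CC) \otimes_B k = \bigoplus_a N^a$ has only the weight zero.

We next bound the degrees of $N$. Let $\tilde B = B \otimes \bigwedge E^{\vee}$ be the Koszul algebra of $[y,x]$ on $E \oplus \fh$, so that $N = H^0(\CC \otimes^L_{\tilde B} k)$. Let $\CN$ and $\CN'$ be the annihilators of $E_P \oplus \fh_P$ and of $E_P$. Then $\Kos$ is the quotient of $\tilde B \otimes \OO_Y$ by the polynomial generators $\CN$ and the exterior generators $\CN'$. If we ignore differentials, its Tor with $k$ is the exterior algebra on $\CN$, placed in cohomological degree $-1$, tensored with the divided power algebra on $\CN'$, placed in degree $-2$. Hence the part of $\Kos \otimes^L_{\tilde B} k$ of internal degree $\delta$ is a sheaf in cohomological degree $-\delta$. So $N_{\delta} = 0$ for $\delta > \dim Y$.

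Now let $\delta \leq \dim Y$, so that $2\delta \leq \sum_i d_i(d_i-1)$. The terms of $\Kos_{\delta}$ are homogeneous bundles, whose weights $\lambda$ are sums of at most $\delta$ weights of $\End(V)$. Let $\varrho$ be the half sum of the positive roots of $H$. For any coroot $\beta$ of $\GL(V_i)$ we have
$$|\langle \lambda + \varrho,\beta \rangle| \leq 2\delta + d_i - 1 < \ell.$$
By strong linkage, the composition factors of $H^*(\CC)_{\delta}$ have highest weights in the lowest alcove. These simple modules are both Weyl modules and induced modules, so there are no higher Ext groups between them (\cite{J}, II.6.13, II.5.6 and II.4.13). Thus $H^*(\CC)_{\delta}$ is semisimple and has no higher $H$-cohomology. In particular $N_{\delta}$ is a quotient of
$$H^0(\CC)_{\delta}^H = H^0(P,\Kos_{P,\delta}),$$
where $\Kos_P$ is the fiber of $\Kos$ at the base point and the right side is hypercohomology.

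Let $M = \prod_{i,j} \GL(\gr_j V_i)$, and let $\Kos_M \subseteq \Kos_P$ be the analogous Koszul complex for $\gr V$. Choose a central cocharacter of $M$ with positive weights on the endomorphisms that lower the flag. Its weights on $\Kos_P/\Kos_M$, and on the functions on the unipotent radical of $P$ modulo constants, are negative. Hence $R\Gamma(P,\Kos_P) = R\Gamma(M,\Kos_M)$. The terms of $\Kos_{M,\delta}$ have no higher $M$-cohomology, by the same estimate on weights. So $N_{\delta}$ is spanned by $M$-invariant polynomials in $\gr x$ and $\gr y$. By Donkin's theorem~\cite{Do}, these are generated by the coefficients of characteristic polynomials of words. As $\ell > d_i$, traces suffice.
\end{proof}

\begin{remark}
Take $e = 1$ and complete flags. The complex $\CC$ is defined over $\ZZ$, so the theorem also holds in characteristic zero. There Ginzburg~\cite{Gi} identifies $H^0(\CC)$ with the functions on the normalization of the isospectral commuting variety of $\mathfrak{gl}_n$. The theorem says that this variety is already normal. Over the locus of pairs with a cyclic vector, this is due to Haiman~\cite{Ha}.
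\end{remark}

\section{Flags of Galois representations} \label{sec:flags}

Let $A$ be a coefficient ring and let $\rho: G_F \rightarrow \GL_n(A)$. Consider the increasing flags in $A^n$ whose $j$th graded piece has rank $\alpha_j$. Those that are stable under $I'$ form a smooth projective $A$-scheme, on which $\Gamma_q$ acts.

\begin{definition}
We let $\Fl_{\alpha}(\rho)$ be the derived fixed point scheme of this action, and put $\CE_{\alpha}(\rho) = R\Gamma(\Fl_{\alpha}(\rho),\OO)$.
\end{definition}

The underlying classical scheme parameterizes the stable flags. The formation of $\CE_{\alpha}(\rho)$ commutes with derived base change. The graded pieces of a flag are representations of ranks $\alpha_j$, and the derived schemes of representations are classical because the $X_{q,m}$ are complete intersections. So Theorem~\ref{thm:known}(2) makes $H^0(\CE_{\alpha}(\rho))$ a $Z_{\alpha} \otimes A$-algebra.

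There is an explicit description when $I'$ acts trivially. Write $G = \GL_n$, let $P_{\alpha}$ be the parabolic of type $\alpha$, and let $\fp$ be the bundle on $G/P_{\alpha}$ of endomorphisms preserving the flag. Let $\tilde G$ be the scheme of pairs $(\phi,\sigma) \in G^2$ together with a flag that both preserve. It is open in the total space of $\fp \oplus \fp$. Let $\CE$ be the derived direct image of the Koszul complex on $\tilde G$ of the section
\begin{equation} \label{eq:relation}
\phi\sigma\phi^{-1} - \sigma^q
\end{equation}
of $\fp$. It is a module over the corresponding Koszul complex on $G^2$, so it defines a complex on $X_{q,n}$. The presentation complex of $\Gamma_q$ is aspherical, so $\CE_{\alpha}(\rho)$ is the derived pullback of $\CE$ to $\Spec A$.

\begin{theorem} \label{thm:flags}
Suppose that $\ell > \dim_k \End(\rhobar^{\mathrm{ss}})$, and let $R = R_{\rhobar}^{\Box}$. Then $\CE_{\alpha}(\rho^{\Box})$ is concentrated in degree zero. It is a maximal Cohen--Macaulay $R$-module (possibly zero), and a quotient of $Z_{\alpha} \otimes R$.
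\end{theorem}
\begin{proof}
A flag stable under $I'$ is a collection of flags in the multiplicity spaces. By (\ref{eq:tame}) and Shapiro's lemma, $\Fl_{\alpha}(\rho)$ is therefore a disjoint union of products of derived flag schemes of the $\rho_{\tau}$. This decomposition is compatible with Theorem~\ref{thm:known}(2), and the hypothesis on $\ell$ passes to each $\rhobar_{\tau}$. So it suffices to treat the complex $\CE$ near a point $\rhobar$ of $X_{q,n}$.

We first show that, near $\rhobar$, the complex $\CE$ has no cohomology in positive degrees and $H^0(\CE)$ is generated by $Z_{\alpha}$. These conditions define an open $G$-stable subset. As $\rhobar^{\mathrm{ss}}$ lies in the closure of the orbit of $\rhobar$, we may assume that $\rhobar = (s,1)$ with $s$ semisimple. Let $H$ be the centralizer of $s$.

By Nakayama's lemma we may reduce modulo $\ell$, restrict to $\Sigma = sH \times G$, and complete at $(s,1)$. The conjugation map $G \times \Sigma \rightarrow G^2$ is smooth near this point, so $\Sigma$ is transverse to $\tilde G$. Write $\phi = s(1+y)$ and $\sigma = 1 + x$, where $y \in \fh$. Over the completion, a flag is stable under $\phi$ exactly when it is graded by the eigenspaces of $s$ and stable under $y$. The preimage of the completion in $\tilde G$ is thus a disjoint union, over the varieties $Y$ of graded flags, of the completions of $\fh_P \oplus \fp$ along the zero section. The characteristic polynomials of $\phi$ on the graded pieces separate the different $Y$. So we may treat them one at a time.

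Let $E$ be the $q$-eigenspace of $\Ad(s)$ on $\End(k^n)$, and let $E'$ be the sum of the other eigenspaces. Write $x = x_E + x_{E'}$. Give $y$, $x_E$ and $x_{E'}$ the weights $1$, $2$ and $3$, and give the Koszul generators weight $3$. The section (\ref{eq:relation}) equals
$$q[y,x_E] + (\Ad(s) - q)x_{E'} + (\text{terms of weight at least } 4).$$
Our Koszul complex therefore has a complete filtration, and the associated graded is the Koszul complex of the two displayed terms. The second term cuts out $x_{E'} = 0$ transversally, so it can be removed along with the variables $x_{E'}$.

Let $e$ be the order of $q$ in $k^{\times}$, and group the eigenvalues of $s$ into orbits under multiplication by $q$. Each orbit gives a $\ZZ/e$-graded space. The graded complex computes the tensor product of the corresponding complexes $\CC$ of section~\ref{sec:quivers}. The $d_i$ are multiplicities in $\rhobar^{\mathrm{ss}}$, so Theorem~\ref{thm:koszul} applies.

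Each trace in that theorem is the leading term of an element of $Z_{\alpha}$. To see this, let $s_i$ be an eigenvalue of $s$, and choose a polynomial $\epsilon_i$ in $\phi$ that approximates the corresponding projector to high order. Then $\epsilon_i(s_i^{-1}\phi - 1)$ and $\epsilon_{i+1}(\sigma - 1)\epsilon_i$ have as leading terms the components of $y$ and of $x_E$. Traces of words in these elements on the graded pieces of the flag come from $Z_{\alpha}$.

We can thus lift a finite set of homogeneous module generators to $Z_{\alpha}$. This gives a map to our complex from a complete filtered free module. Its cone lies in negative cohomological degrees, because the associated graded of the cone does. Both conditions follow.

It remains to use duality. The canonical bundle of $G/P_{\alpha}$ is $\det \fp$, so that of $\tilde G$ is $(\det \fp)^{-1}$. The dual of the Koszul complex of (\ref{eq:relation}) is its twist by $\det \fp[-\dim P_{\alpha}]$. Grothendieck duality for $\tilde G \rightarrow G^2$ therefore gives
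$$R{\mathcal H}om_{G^2}(\CE,\OO) \cong \CE[-n^2].$$
Near $\rhobar$, the cohomology of $\CE$ lies in degrees $\leq 0$ and is supported in codimension at least $n^2$. So the left side lies in degrees $\geq n^2$. Hence $\CE$ is a sheaf, and its only nonzero Ext into $\OO$ is in degree $n^2$. That is, it is maximal Cohen--Macaulay on $X_{q,n}$.
\end{proof}

\section{The local Langlands correspondence in families} \label{sec:langlands}

We can now compare the two sides. At the generic points of the deformation space this is a classical computation.

\begin{lemma} \label{lemma:generic}
Let $\fa$ be a minimal prime of $R = R_{\rhobar}^{\Box}$, and let $\kappa$ be an algebraic closure of its residue field. Then the $Z_{\alpha} \otimes \kappa$-modules $\pi(\rho^{\Box})^{(\alpha)} \otimes_R \kappa$ and $H^0(\CE_{\alpha}(\rho^{\Box})) \otimes_R \kappa$ are isomorphic.
\end{lemma}
\begin{proof}
In characteristic zero, the matrix $\sigma$ on $X_{q,m}$ lies in finitely many conjugacy classes, and for fixed $\sigma$ the matrix $\phi$ ranges over a coset of the centralizer. The Weil--Deligne representation at $\fa$ is therefore a sum of special representations with independent unramified twists. Write their semisimplifications as
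$$\tau_i \oplus \tau_i\nu \oplus \dots \oplus \tau_i\nu^{m_i-1},$$
with $\tau_i$ irreducible. No $\tau_i$ is a twist of another by a power of $\nu$.

The constituents are distinct, so the scheme of stable flags is finite and reduced. Its points are the ways of cutting each of these segments into consecutive, possibly empty, pieces, which are then assigned to the graded pieces of the flag with higher powers of $\nu$ coming earlier. The second module is a sum of lines, one for each such flag. On each line $Z_{\alpha}$ acts through the graded pieces.

The fiber of $\pi(\rho^{\Box})$ is the irreducible representation induced from the corresponding generalized Steinberg representations. By the geometric lemma and~\cite{Ze}, Proposition 9.5, the constituents of its Jacquet module are indexed by the same ways of cutting the segments. Each constituent is generic, and its supercuspidal support matches the graded pieces of the flag. These supports are distinct, so the first module is the same sum of lines.
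\end{proof}

\begin{theorem} \label{thm:main}
Let $A$ be any complete Noetherian local $W(k)$-algebra with residue field $k$, and let $\rho: G_F \rightarrow \GL_n(A)$. Suppose that $\ell > n^2$, or merely that $\ell > \dim_k \End(\rhobar^{\mathrm{ss}})$. Then there is a co-Whittaker $A[G_n]$-module $\Pi(\rho)$, unique up to isomorphism, such that
$$\Pi(\rho)^{(\alpha)} \cong H^0(\Fl_{\alpha}(\rho),\OO)$$
as $Z_{\alpha} \otimes A$-modules for every composition $\alpha$ of $n$. Moreover:
\begin{enumerate}
\item $\Pi(\rho \otimes_A A') \cong \Pi(\rho) \otimes_A A'$ for every map $A \rightarrow A'$ of coefficient rings.
\item $\Pi(\rho^{\Box})$ is the Emerton--Helm family $\pi(\rho^{\Box})$.
\item For every compact open subgroup $K$ of $G_n$ of pro-order prime to $\ell$, the $R_{\rhobar}^{\Box}$-module $\pi(\rho^{\Box})^K$ is maximal Cohen--Macaulay.
\end{enumerate}
\end{theorem}
\begin{proof}
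Write $R = R_{\rhobar}^{\Box}$ and $\pi = \pi(\rho^{\Box})$, and let $e$ be a primitive idempotent of $Z_{\alpha}$. The module $e\pi^{(\alpha)}$ is cyclic over $eZ_{\alpha} \otimes R$ by Lemma~\ref{lemma:cyclic}, and it is $R$-torsion free because $\pi$ is. By Theorem~\ref{thm:flags}, $e\CE_{\alpha}(\rho^{\Box})$ has the same two properties. The annihilator of a torsion free module is determined at the minimal primes of $R$. So Lemma~\ref{lemma:generic} shows that the two annihilators agree, and
\begin{equation} \label{eq:main}
\pi^{(\alpha)} \cong \CE_{\alpha}(\rho^{\Box}).
\end{equation}

The representation $\rho$ defines a map $R \rightarrow A$. Put $\Pi(\rho) = \pi \otimes_R A$, which is co-Whittaker. Since $\CE_{\alpha}(\rho^{\Box})$ lies in degree zero, we have
$$\Pi(\rho)^{(\alpha)} \cong H^0(\CE_{\alpha}(\rho^{\Box}) \otimes^L_R A) = H^0(\Fl_{\alpha}(\rho),\OO).$$
This proves existence, as well as (1) and (2).

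For uniqueness, let $V$ be any co-Whittaker module satisfying the formula. The case $\alpha = (n)$ determines the map $Z_n \rightarrow A$. So $V = W/V'$ for a submodule $V'$ of the fixed module $W = W_n \otimes_{Z_n} A$. As $eW^{(\alpha)}$ is cyclic, its submodule $e(V')^{(\alpha)}$ is determined by the annihilator of $eV^{(\alpha)}$, and hence by $\rho$. If $V''$ is a second such submodule, then all the functors $(-)^{(\alpha)}$ kill $(V'+V'')/V'$ and $(V'+V'')/V''$. Thus $V' = V''$.

For (3), choose a system of parameters of $R$, and consider its Koszul homology on $\pi$ in positive degrees. By (\ref{eq:main}) and Theorem~\ref{thm:flags}, all the functors $(-)^{(\alpha)}$ kill this homology, so it is zero. Taking $K$-invariants is exact, so the system of parameters is regular on the finite $R$-module $\pi^K$.
\end{proof}

\begin{corollary}
Keep the hypotheses of Theorem~\ref{thm:main}, and let $K$ be as in (3).
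\begin{enumerate}
\item If $A$ is the quotient of a power series ring over $R_{\rhobar}^{\Box}$ by a regular sequence, then $\Pi(\rho)^K$ is a maximal Cohen--Macaulay $A$-module.
\item If $\Hom_{G_F}(\rhobar,\rhobar \otimes \nu) = 0$, then $\Pi(\rho)^K$ is free over $A$ for every deformation $\rho$ of $\rhobar$.
\end{enumerate}
\end{corollary}
\begin{proof}
A regular sequence remains regular on a maximal Cohen--Macaulay module, which gives (1). In case (2) the ring $R_{\rhobar}^{\Box}$ is regular by Tate duality, so its maximal Cohen--Macaulay modules are free.
\end{proof}

\begin{remark} \label{rem:small}
The module $\pi(\rho^{\Box}) \otimes_R A$ can be formed for every $\ell \neq p$. For small $\ell$ we do not know whether the formula of Theorem~\ref{thm:main}, or part (3), holds. Sections~\ref{sec:vanishing} and~\ref{sec:lattices} are valid in all positive characteristics, and the size of $\ell$ enters only twice. In Proposition~\ref{prop:hodge} we divide by the degree of a splitting field. In Theorem~\ref{thm:koszul} we use semisimplicity to lift generators of weight zero to invariants.
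\end{remark}

\begin{example}
The derived structure cannot be omitted. Take $n = 2$, $\ell \geq 5$, $q \equiv 1$ modulo $\ell$, and $\rhobar$ trivial. Every line is stable, so the classical scheme of flags is $\PP^1$, and it has only constant functions. But $H^1(\Gamma_q,k)$ has dimension two, so the structure sheaf of $\Fl_{(1,1)}(\rhobar)$ has cohomology $(\Omega^1_{\PP^1})^{\oplus 2}$ in degree $-1$. The Jacquet module of $\Pi(\rhobar)$ therefore has dimension
$$h^0(\PP^1,\OO) + 2h^1(\PP^1,\Omega^1) = 3.$$
The generic constituent accounts for one dimension. The special fiber of the universal family is thus an extension of the Steinberg representation by a module with two one-dimensional constituents.
\end{example}

\end{document}
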